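# The sharp arithmetic threshold for homogeneous quasi-periodic spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Damanik, Goldstein and Lukic proved that a Schrödinger operator with a small analytic quasi-periodic potential and a Diophantine frequency has homogeneous spectrum. For two frequencies, we replace the Diophantine condition by $2\beta(\omega)<\kappa$, where $\kappa$ is the decay rate of the Fourier coefficients. We show that the conclusion fails when $2\beta(\omega)>\kappa$. For any number of frequencies, a Brjuno-type condition suffices. We also prove that the almost Mathieu spectrum is homogeneous for $|\log\lambda|>2\beta(\alpha)$ and is not homogeneous for $|\log\lambda|<2\beta(\alpha)$.

## 1. Introduction

A closed set $\Sigma\subset\mathbb R$ is *$\tau$-homogeneous* if
$$|\Sigma\cap(E-\sigma,E+\sigma)|\ge\tau\sigma\qquad(E\in\Sigma,\ 0<\sigma<\operatorname{diam}\Sigma).$$
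It is *homogeneous* if this holds for some $\tau>0$. If $\Sigma$ is bounded below, then necessarily $\tau\le1$.

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, with normalized measure. Let $\nu\ge2$, let $\omega\in\mathbb R^\nu$ be rationally independent, and fix any norm $|\cdot|$ on $\mathbb R^\nu$. We study
$$H_\theta=-\frac{d^2}{dx^2}+U(\theta+\omega x)\quad\text{on }L^2(\mathbb R).\tag{1}$$
Let $\mathcal P(\varepsilon,\kappa)$ be the set of real mean-zero $U$ on $\mathbb T^\nu$ with $|\hat U(k)|\le\varepsilon e^{-\kappa|k|}$. It is compact in the uniform metric.

For irrational $\alpha$ we also study
$$(H_\theta u)_n=-u_{n+1}-u_{n-1}+v(\theta+2\pi n\alpha)u_n\quad\text{on }\ell^2(\mathbb Z).\tag{2}$$
The substitution $u_n\mapsto(-1)^nu_n$ gives the usual sign convention. The almost Mathieu operator has $v=2\lambda\cos\theta$ with $\lambda>0$.

In both settings $\Sigma$ is the spectrum, $N$ the integrated density of states, and $L$ the Lyapunov exponent. Put
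$$\beta(\omega)=\limsup_{|k|\to\infty}\frac{-\log|k\cdot\omega|}{|k|},\qquad \beta(\alpha)=\limsup_{k\to\infty}\frac{-\log\operatorname{dist}(k\alpha,\mathbb Z)}{k}.$$

### Previous results

- Damanik, Goldstein and Lukic [DGL] proved that (1) has $\frac12$-homogeneous spectrum if $\omega$ is Diophantine and $U\in\mathcal P(\varepsilon,\kappa)$, with $\varepsilon$ small in terms of $\kappa$ and the Diophantine constants. Their Question 3.2 asks for which $\lambda$ the almost Mathieu spectrum is homogeneous.
- Under Diophantine conditions, homogeneity was later proved for (2) with positive Lyapunov exponent [DGSV] and with small finitely smooth potentials [CW].
- Leguil, You, Zhao and Zhou [LYZZ] treated the subcritical regime of (2) when $\beta(\alpha)=0$. They proved that the almost Mathieu spectrum is homogeneous if $\beta(\alpha)=0$ and $\lambda\ne1$.
- Liu and Shi [LS] treated (2) for small potentials analytic in a strip of width $C\beta(\alpha)$, where $C$ is a large unspecified constant. For the almost Mathieu operator their condition is $|\log\lambda|>C\beta(\alpha)$.
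- Avila, Last, Shamis and Zhou [ALSZ] proved that for $|\log\lambda|<\frac23\beta(\alpha)$ the almost Mathieu spectrum is not homogeneous and $N$ is not Hölder continuous. A theorem of Han and Schlag [HS] gives Hölder continuity for $|\log\lambda|>4\beta(\alpha)$.

### New results

Let $\Omega(K)=2+\max_{0<|k|\le K}|k\cdot\omega|^{-1}$, and consider the condition
$$\sum_{n}\big(2^{-n}\log\Omega(2^n)\big)^{1/2}<\infty.\tag{B}$$
It holds for Diophantine $\omega$, and more generally if $|k\cdot\omega|\ge c\exp(-|k|/\log^3(2+|k|))$. For $\nu=2$ put $c_0=\frac12|(-\omega_2,\omega_1)|$.

**Theorem A.** *Consider (1).*

1. *Let $\nu=2$ and $\beta(\omega)\le\beta_1<\kappa/2$. There is $\varepsilon_0>0$, depending only on $\kappa,\beta_1,c_0$ and the norm, such that $\Sigma$ is homogeneous for every $U\in\mathcal P(\varepsilon_0,\kappa)$.*
2. *Let $\nu=2$ and $\beta(\omega)>\kappa/2$. For every sufficiently small $\varepsilon>0$, $\Sigma$ is not homogeneous for a residual set of $U\in\mathcal P(\varepsilon,\kappa)$.*
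3. *Assume either the hypothesis of part 1, or (B) with any $\nu\ge2$. There are $c,C>0$ such that $\Sigma$ is $(1-C\varepsilon^c)$-homogeneous for all small $\varepsilon$ and all $U\in\mathcal P(\varepsilon,\kappa)$.*

Part 3 contains the main theorem of [DGL], with an asymptotically optimal constant.

For (2), let $L(E,y)$ be the Lyapunov exponent of $A_E(\cdot+iy)$, where $A_E=\begin{pmatrix}v-E&-1\\1&0\end{pmatrix}$.

**Theorem B.** *Let $v$ be real on $\mathbb T$ and holomorphic in $|\operatorname{Im}\theta|<h$. Suppose $L(E,y)=0$ for all $E\in\Sigma$ and $|y|<h$. If $0<2\beta(\alpha)<h$, then $\Sigma$ is homogeneous.*

**Theorem C.** *Consider the almost Mathieu operator with $\lambda\neq1$.*

1. *If $|\log\lambda|>2\beta(\alpha)$, then $\Sigma$ is homogeneous and $N$ is Hölder continuous.*
2. *If $|\log\lambda|<2\beta(\alpha)$, then $\Sigma$ is not homogeneous and $N$ is not Hölder continuous.*

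For $\lambda=1$ the spectrum is known to have measure zero. So Theorem C answers Question 3.2 of [DGL] except when $|\log\lambda|=2\beta(\alpha)>0$. We do not treat the equality cases, and we do not claim that (B) is optimal for $\nu\ge3$.

### Method

We estimate the Lyapunov exponent inside the gaps instead of the lengths of the gaps. Section 2 shows that this suffices. In the Diophantine case these quantities, the slit heights of the comb domain, were estimated in [BDGL].

The iteration in Section 3 uses the non-resonant elimination and the Floquet step of Hou and You [HY]. We arrange it to lose almost no analyticity and to control the degree of the conjugacies. Section 5 passes to the lattice using results of Avila [A1] and You–Zhou [YZ], for which we include short proofs. Section 6 proves the negative results by studying local ground state energies.

### Standard facts

We use the following. For (S1) and (S2) see [JM, J, AS].

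**(S1)** $N$ is continuous and $\operatorname{supp}dN=\Sigma$. The function $L\ge0$ is subharmonic on $\mathbb C$, and is positive and harmonic off $\Sigma$. The Thouless formula gives
$$\partial_yL(x+iy)=\int\frac{y\,dN(t)}{(x-t)^2+y^2}\qquad(y>0).$$

**(S2)** A real $E$ lies outside $\Sigma$ exactly when the transfer matrices are uniformly hyperbolic. In that case $2\pi N(E)\in\mathbb Z^\nu\cdot\omega$ for (1), and $N(E)\in\mathbb Z+\alpha\mathbb Z$ for (2). Up to orientation, solutions rotate by the mean angle $\pi N(E)$ per unit length.

**(S3)** For the almost Mathieu operator:

- $\Sigma_\lambda=\lambda\Sigma_{1/\lambda}$ and $N_\lambda(\lambda E)=N_{1/\lambda}(E)$ [AS].
- $L(E,y)=\max(0,\log\lambda+|y|)$ for $E\in\Sigma$ [A2].
- As $p/q\to\alpha$, the spectra at frequency $p/q$ lie within $o(1)$ of $\Sigma$, uniformly in $\theta$ [AMS].

**(S4)** If $M\in SL(2,\mathbb C)$ and $\operatorname{Re}\operatorname{tr}M\ge-1$, its principal logarithm is
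$$X=g(\tfrac12\operatorname{tr}M)\,(M-\tfrac12\operatorname{tr}M),\qquad g(\cosh x)=x/\sinh x.$$
The function $g$ is holomorphic and bounded in this range, and real at real points. Hence $\|X\|\le C\|M\|$. The eigenvalues $\pm x$ of $X$ satisfy $|x|\le\pi+\log\|M\|$, and $\|e^{sX}\|\le e^{|sx|}(1+|s|\|X\|)$ for $s\in\mathbb C$.

## 2. A criterion for homogeneity

**Lemma 1.** *Let $I$ be an open interval of length $2\sigma$ centered at a point of $\Sigma$. Suppose that, for some $\delta,C_0,\gamma>0$, any $E,E'$ in different components of $I\setminus\Sigma$ satisfy*
$$\min\big(L(E),L(E')\big)\le\min\big(\delta,\ C_0|N(E)-N(E')|^{1+\gamma}\big).\tag{3}$$
*Then $|\Sigma\cap I|\ge(1-C\delta^{\gamma/(1+\gamma)})\sigma$, where $C=C(C_0,\gamma)$.*

*Proof.* Let $s=dN(I)>0$. By (S1), for $x\in I$,
$$L(x+i\sigma)\ge s\int_0^\sigma\frac{y\,dy}{5\sigma^2}=\frac s{10}.\tag{4}$$

Take finitely many components $I_0,I_1,\dots$ of $I\setminus\Sigma$, with midpoints $x_j$, ordered so that $L(x_j)$ is nonincreasing. Put $y_j=|I_j|/4$. Harnack's inequality in the disc with diameter $I_j$ gives $L(x_j+iy_j)\le3L(x_j)$.

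Since $L$ is positive and harmonic in the upper half-plane, its Poisson representation shows that $L(x+iy)/y$ is nonincreasing in $y$. Together with (4), this gives
$$|I_j|\le120\,\sigma L(x_j)/s.$$

Two of the numbers $N(x_0),\dots,N(x_j)$ differ by at most $s/j$. So (3) gives $L(x_j)\le\min(\delta,C_0(s/j)^{1+\gamma})$ for $j\ge1$. Therefore
$$\sum_{j\ge1}|I_j|\le\frac{120\sigma}s\int_0^\infty\min\big(\delta,C_0(s/x)^{1+\gamma}\big)\,dx=C\delta^{\gamma/(1+\gamma)}\sigma.$$
Finally $|I_0|\le\sigma$, because the center of $I$ lies in $\Sigma$. ∎

**Remark.** If only the second bound in (3) is known, we may take $\delta=C_0\,dN(I)^{1+\gamma}$. Then $|\Sigma\cap I|\ge\sigma/2$ whenever $dN(I)$ is small enough.

## 3. The Lyapunov exponent in a gap

### 3.1. Notation

We identify $SL(2,\mathbb R)$ with $SU(1,1)$ by the Cayley transform. A *system* is an equation $y'=\mathcal A(\theta+\omega x)y$ with
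$$\mathcal A=(a,b):=\begin{pmatrix}ia&b\\\bar b&-ia\end{pmatrix},\qquad a:\mathbb T^\nu\to\mathbb R,\quad b:\mathbb T^\nu\to\mathbb C.$$
Put $J=\operatorname{diag}(i,-i)$ and $\|f\|_h=\sum_k|\hat f(k)|e^{h|k|}$. For matrices we take the maximal row sum of these norms. This norm is submultiplicative, and $\|(a,b)\|_h=\|a\|_h+\|b\|_h$. The *modes* of $f$ are the $k$ with $\hat f(k)\ne0$.

The Lyapunov exponent and rotation number of a system satisfy
$$L(\mathcal A)\le\sup|b|,\qquad|\operatorname{rot}(\rho J+F)-\rho|\le\|F\|_0.$$
We say that $\mathcal A$ has *label* $m\in\mathbb Z^\nu$ if $2\operatorname{rot}\mathcal A=m\cdot\omega$. We call it *terminal* if it is uniformly hyperbolic with label $0$.

A conjugacy $B:\mathbb T^\nu\to SU(1,1)/\{\pm I\}$ replaces $\mathcal A$ by $B^{-1}\mathcal AB-B^{-1}\partial_\omega B$. It has *degree* $n$ if it is homotopic to $Z_n=e^{(n\cdot\theta)J/2}$. It preserves $L$ and uniform hyperbolicity, and subtracts $n\cdot\omega$ from $2\operatorname{rot}$. The map $Z_n$ itself sends $(a,b)$ to $(a-n\cdot\omega/2,\ be^{-in\cdot\theta})$.

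All estimates in this section are uniform in $\rho\in\mathbb R$.

### 3.2. Three lemmas

**Lemma 2** (cf. [HY]). *Let $\eta>0$ be smaller than an absolute constant, and let $\|F\|_h\le\eta^2$. Then $\rho J+F$ is conjugate, with degree $0$, to $\rho J+(a,b)$, where $\|(a,b)\|_h\le2\eta^2$, the modes of $a$ satisfy $|k\cdot\omega|<\eta$, and the modes of $b$ lie in*
$$\mathcal R=\{k:|k\cdot\omega-2\rho|<\eta\}.$$

*Proof.* Let $\Pi$ be the projection onto the remaining modes. The derivation $D=\partial_\omega-[\rho J,\cdot\,]$ multiplies the modes of the two components by $ik\cdot\omega$ and $i(k\cdot\omega-2\rho)$. So $\|D^{-1}\|\le1/\eta$ on the range of $\Pi$.

For $W$ in this range put $Y=D^{-1}W$. Conjugation by $e^Y$ gives $\rho J+Q(W)-W$, where
$$Q(W)=e^{-Y}Fe^Y-\int_0^1(e^{-sY}We^{sY}-W)\,ds.$$
On the ball $\|W\|_h\le2\eta^2$ we have $\|Y\|_h\le2\eta$. Hence $\|Q(W)\|_h\le(1+C\eta)\eta^2$, and $Q$ has Lipschitz constant at most $C\eta$. Take the fixed point of $\Pi Q$. ∎

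The set $\mathcal R$ is nonempty, since $\mathbb Z^\nu\cdot\omega$ is dense. Whenever we apply Lemma 2, $n$ denotes an element of $\mathcal R$ of least norm.

**Lemma 3.** *Let $\Lambda$ be constant, $\|\Lambda\|\le M$, and $\|F\|_h\le r\le M$. Then either $\Lambda+F$ is terminal, or a constant conjugacy takes it to $\rho J+F'$ with $\|F'\|_h\le C\sqrt{Mr}$.*

*Proof.* Work in $sl(2,\mathbb R)$. After a rotation, $\Lambda=\begin{pmatrix}0&x\\y&0\end{pmatrix}$ with $|y|\le|x|\le M$. Put $s=\min(\sqrt{M/r},\sqrt{|x/y|})$, where the second entry is $\infty$ if $y=0$. A diagonal conjugacy replaces $(x,y)$ by $(x/s,sy)$ and leaves a perturbation of norm at most $C\sqrt{Mr}$.

If $s=\sqrt{M/r}$, the new constant is also $O(\sqrt{Mr})$, and we take $\rho=0$.

Otherwise the new constant is antisymmetric or symmetric. An antisymmetric matrix corresponds to some $\rho J$. A symmetric one is absorbed in $F'$, unless its norm exceeds a large multiple of $\sqrt{Mr}$. In that case the cone of half-angle $\pi/4$ about its expanding eigenvector is invariant under the perturbed flow, and vectors in it grow exponentially. The system is then terminal. ∎

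The next lemma is the source of the sharp factor $2$.

**Lemma 4.** *In Lemma 2, suppose that $|k\cdot\omega|\ge2\eta$ for $0<|k|<K$, and that the system has label $m$. Then*
$$L\le Ce^{-h\min(|m|,K/2)}.$$

*Proof.* After applying Lemma 2 we have $L\le\sup|b|\le M:=e^{-h|n|}$. So we may assume $|n|<K/2$ and $n\ne m$.

Nonzero modes of $a$ have norm at least $K$. Elements of $\mathcal R\setminus\{n\}$ have norm at least $K-|n|$. Conjugation by $Z_n$ therefore gives $(d,g)+F_1$, with $d,g$ constant and
$$|g|\le M,\qquad\|F_1\|_0\le r:=e^{-h(K-|n|)}\le M.$$
This system has label $m-n\neq0$, so it is not terminal.

If $|d|\ge2M$, a constant matrix of bounded norm conjugates $(d,g)$ to a multiple of $J$, and $L\le Cr$. Otherwise Lemma 3 gives $L\le C\sqrt{Mr}$. Both bounds are at most $Ce^{-hK/2}$. ∎

### 3.3. The inductive step

For $\nu=2$, the identity $(j\cdot\omega)k-(k\cdot\omega)j=\det(j,k)(-\omega_2,\omega_1)$ gives
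$$2c_0\le|j||k\cdot\omega|+|k||j\cdot\omega|\quad\text{for linearly independent }j,k\in\mathbb Z^2.\tag{5}$$

**Lemma 5.** *Fix $h_0>0$. Let $t$ be large, $\eta=e^{-t/2}$, $0<\Delta<h\le h_0$, and $\|F\|_h\le e^{-t}$. Assume one of the following.*

*(a) $|k\cdot\omega|\ge2\eta$ for $0<|k|<R$, where $\Delta^2R\ge8h_0t$.*

*(b) $\nu=2$, $\Delta=1/t$, and some primitive $q\in\mathbb Z^2$ satisfies $|q|<8h_0t^3$ and $0<\hbar:=q\cdot\omega<2\eta$.*

*Then $\rho J+F$ is conjugate either to a terminal system or to $\rho'J+F'$ with $\|F'\|_{h-\Delta}\le e^{-2t}$. The degree of the conjugacy has norm at most $\Delta R/(4h_0)$ in case (a), and at most $C/(t\hbar)$ in case (b). The constant $C$ and the lower bound on $t$ depend only on $h_0$, the norm and, in case (b), $c_0$.*

*Proof.* In case (a) put $\Gamma=\{0\}$. In case (b) put $\Gamma=\mathbb Zq$ and $R=c_0/\hbar$. Then $R\ge c_0e^{t/2}/2$, so $\Delta^2R/t\to\infty$ as $t\to\infty$. In both cases
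$$|k\cdot\omega|<2\eta\quad\Longrightarrow\quad k\in\Gamma\ \text{ or }\ |k|\ge R.\tag{6}$$
In case (b) this follows from (5) and $2\eta|q|\le c_0$. Apply Lemma 2.

*Case 1: $|n|>\Delta R/(4h_0)$.* Let $a_\Gamma$ be the part of $a$ with modes in $\Gamma$. Then
$$\|(a-a_\Gamma,b)\|_{h-\Delta}\le e^{-\Delta^2R/(4h_0)}.$$
This finishes (a), where $a_\Gamma$ is constant.

In (b), solve $\partial_\omega\phi=a_\Gamma-\hat a(0)$ with $\|\phi\|_h\le2\eta^2/\hbar=o(\Delta^2R)$. Conjugation by $e^{\phi J}$ has degree $0$. It replaces $a_\Gamma$ by $\hat a(0)$ and multiplies $b$ by $e^{-2i\phi}$. The remainder is at most $e^{-\Delta^2R/(8h_0)}\le e^{-2t}$.

*Case 2: $|n|\le\Delta R/(4h_0)$.* Conjugate by $Z_n$. All modes now satisfy $|k\cdot\omega|<2\eta$. By (6) the system is $\mathcal G+F_1$, where $\mathcal G$ has modes in $\Gamma$, $\|\mathcal G\|_0\le\eta$, and
$$\|F_1\|_{h-\Delta}\le e^{h|n|-\Delta R}\le e^{-3\Delta R/4}.$$
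In (a), $\mathcal G$ is constant and $\Delta R\ge8t$, so Lemma 3 finishes the proof.

In (b), regard $\mathcal G$ as a function of $\varphi=q\cdot\theta$:
$$\mathcal G=\Big(\sum_la_le^{il\varphi},\ \sum_lb_le^{il\varphi}\Big),\qquad\sum_l|a_l|e^{h|lq|}+\sum_l|b_l|e^{h|n+lq|}\le\eta.$$
Choose a linear functional $\xi$ of norm one with $\xi(q)=|q|$, and put $\mu=\xi(n)/|q|$. Then $|\mu||q|\le|n|$ and $|l+\mu||q|\le|n+lq|$. Consequently
$$\|e^{\mu\varphi J/2}\mathcal G(\varphi)e^{-\mu\varphi J/2}\|\le\eta\qquad(|\operatorname{Im}\varphi|\le h|q|).$$

Let $\hbar\Phi'=\mathcal G\Phi$ with $\Phi(0)=I$. Put $X=\eta|q|/\hbar$, so that $|q|/2\le X=o(\Delta R)$. Apply Gronwall's inequality to $e^{\mu\varphi J/2}\Phi$, first along the real axis and then vertically. Along the real axis the skew-Hermitian term $\mu J/2$ causes no growth. We obtain $\|\Phi(2\pi)\|\le e^{2\pi\eta/\hbar}$ and
$$\|\Phi(\varphi)\|\le e^{h|n|+CX}\qquad(0\le\operatorname{Re}\varphi\le2\pi,\ |\operatorname{Im}\varphi|\le h|q|).$$

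By (S4), $\Phi(2\pi)=\pm e^{2\pi\Lambda}$, where $\Lambda\in su(1,1)$ has norm at most $e^{CX}$ and eigenvalues of modulus at most $C\eta/\hbar$. The function $P=\Phi e^{-\varphi\Lambda}$ is $2\pi$-periodic up to sign. By (S4) it is bounded by $e^{h|n|+CX}$ on the strip. Cauchy's estimates, allowing half-integer modes, give
$$\|P(q\cdot\theta)^{\pm1}\|_{h-\Delta}\le Ct\,e^{h|n|+CX}.$$

The map $P(q\cdot\theta)$ conjugates $\mathcal G$ to $\hbar\Lambda$. Let its degree be $dq$, with $d\in\mathbb Z$. Comparing rotation numbers gives $|d|\hbar\le C\eta$. So the total degree has norm at most $|n|+CX\le C/(t\hbar)$.

The full system becomes $\hbar\Lambda+F_2$, with
$$\|F_2\|_{h-\Delta}\le Ct^2e^{2h|n|+CX-3\Delta R/4}\le e^{-\Delta R/5}.$$
By Lemma 3, it is either terminal or conjugate to $\rho'J+F'$ with $\|F'\|_{h-\Delta}\le e^{CX-\Delta R/10}\le e^{-2t}$. ∎

### 3.4. The gap estimate

**Proposition 6.** *Let $0<h_1<h_0$. There is $\varepsilon_*\in(0,1/10)$ such that every system $\rho J+F$ with $\|F\|_{h_0}\le\varepsilon_*$ has the following properties.*

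*(a) Let $\nu=2$. The system is uniformly hyperbolic or has $L=0$. If it has label $m$, and*
$$K_0\le K\le2|m|,\qquad|k\cdot\omega|\ge c_0/K\quad(0<|k|<K),\tag{7}$$
*then $L\le e^{-h_1K/2}$. Here $\varepsilon_*$ and $K_0$ depend only on $h_0,h_1,c_0$ and the norm.*

*(b) Assume (B). If the system has label $m$, then $L\le Ce^{-h_0|m|/4}$.*

*Proof.* Take $t_0$ large, and put $\varepsilon_*=e^{-t_0}$, $t_j=2^jt_0$ and $\eta_j=e^{-t_j/2}$. We apply Lemma 5 with $t=t_0,t_1,\dots$, stopping if we reach a terminal system.

(a) Take $\Delta_j=1/t_j$. The total loss of width is at most $2/t_0$. At each step, either hypothesis (a) of Lemma 5 holds with $R=8h_0t_j^3$, or hypothesis (b) holds. If the process stops, the system is uniformly hyperbolic. Otherwise $L\le e^{-t_j}$ for all $j$, so $L=0$.

Now assume (7), and let $j$ be the first index with $2\eta_j\le c_0/K$. For $i<j$ we have $t_i\le2\log(2K/c_0)$, so $8h_0t_i^3<K$ if $K_0$ is large. Thus any vector $q$ used at step $i$ has $\hbar\ge c_0/K$. The degrees of the steps $i<j$ therefore have total norm at most
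$$D=\sum_{i<j}\big(2t_i^2+CK/t_i\big)\le C\log^2K+CK/t_0.$$
For large $t_0$ and $K_0$ we have $D<K/2$. So the label stays nonzero, and the process reaches stage $j$. Lemma 4 now gives
$$L\le C\exp\big(-(h_0-2/t_0)(K/2-D)\big)\le e^{-h_1K/2},$$
provided $t_0$, and then $K_0$, are large enough.

(b) Let $R_j$ be the least norm of a nonzero $k$ with $|k\cdot\omega|<2\eta_j$. Take $\Delta_j=(8h_0t_j/R_j)^{1/2}$.

If $2^{l-1}<R_j\le2^l$, then $t_j\le4\log\Omega(2^l)$. Since the $t_j$ grow geometrically, the sum of $\Delta_j$ over these $j$ is at most $C(2^{-l}\log\Omega(2^l))^{1/2}$. Also $R_0\to\infty$ as $t_0\to\infty$. By (B), $\sum\Delta_j\le h_0/2$ for large $t_0$, and hypothesis (a) of Lemma 5 holds at every step.

We may assume $m\ne0$. Let $j$ be the first index with $R_j>|m|$. The earlier degrees have total norm at most $|m|/8$, so the process reaches stage $j$. Apply Lemma 4 with $K=R_j$. ∎

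**Corollary 7.** *In Proposition 6, assume either that $\nu=2$ and $2\beta(\omega)<h_1$, or that (B) holds. There are $C_0,\gamma>0$ such that every system with label $m$ satisfies*
$$L\le C_0|(m-m')\cdot\omega|^{1+\gamma}\quad\text{for all }m'\ne m\text{ with }|m'|\le|m|.$$

*Proof.* Put $k=m-m'$, so $|k|\le2|m|$. Condition (B) implies $\beta(\omega)=0$, so in that case Proposition 6(b) gives the claim.

Let $\nu=2$. Let $q$ minimize $|q\cdot\omega|$ over $0<|q|\le|k|$, and put $K=|q|$. The vector $q$ is primitive. Hence every $j$ with $0<|j|<K$ is independent of $q$, and (5) gives $2c_0\le2K|j\cdot\omega|$. So (7) holds if $K\ge K_0$.

It follows that $L\le Ce^{-h_1K/2}$; for $K<K_0$ this is trivial. Choose $\beta_2\in(\beta(\omega),h_1/2)$. Then $|k\cdot\omega|\ge|q\cdot\omega|\ge ce^{-\beta_2K}$, and we take $1+\gamma=h_1/(2\beta_2)$. ∎

## 4. Proof of Theorem A, parts 1 and 3

Under the hypothesis of part 1, choose $2\beta_1<h_1<h_0<\kappa$. Under (B), take $h_0=\kappa/2$. Put $s=\|U\|_{h_0}\le C\varepsilon$. We may assume $s>0$. Note that $\Sigma\subset[-s,\infty)$.

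For $E\ge-s$ put $\rho=\sqrt{\max(E,s)}$. In the coordinates $(\rho\psi,\psi')$, the eigenvalue equation has matrix
$$\rho\begin{pmatrix}0&1\\-1&0\end{pmatrix}+\frac{U-E+\rho^2}{\rho}\begin{pmatrix}0&0\\1&0\end{pmatrix}.\tag{8}$$
The second term has $\|\cdot\|_{h_0}$-norm at most $C\sqrt\varepsilon$, uniformly in $E$. Thus Proposition 6 applies for small $\varepsilon$, with the dependence stated in part 1.

Let $E,E'$ lie in different components of $\mathbb R\setminus\Sigma$. By (S1) and (S2) they have distinct labels $m,m'$, say with $|m|\ge|m'|$. Then $m\neq0$, so $E>\min\Sigma\ge-s$. Corollary 7 and (8) give
$$L(E)\le\min\big(C\sqrt\varepsilon,\ C|N(E)-N(E')|^{1+\gamma}\big).$$
Lemma 1 now proves part 3.

For part 1, note that $N$ is uniformly continuous. Indeed, comparison with the free operator gives $N(E)-\sqrt E/\pi\to0$ as $E\to\infty$. By the remark after Lemma 1, there is $\sigma_0>0$ such that
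$$|\Sigma\cap(E-\sigma,E+\sigma)|\ge\sigma/2\qquad(E\in\Sigma,\ \sigma\le\sigma_0).$$
The set $\Sigma$ is unbounded above, and its bounded gaps have length at most $2\|U\|_\infty$. So for $\sigma>\sigma_0$, the interval $(E-\sigma,E+\sigma)$ contains at least $c\sigma$ disjoint intervals of radius $\sigma_0$ centered in $\Sigma$. This proves homogeneity. ∎

## 5. Proof of Theorem B

Since $\beta(\alpha)>0$, there are $\beta_2>0$ and reduced fractions $p/q$ with $q\to\infty$ and $|\alpha-p/q|\le e^{-\beta_2q}$. Put $\alpha_q=2\pi p/q$.

Call a sequence of functions indexed by $q$ *moderate* if, for each $h'<h$, its terms are eventually holomorphic and bounded by $e^{o(q)}$ on $|\operatorname{Im}\theta|\le h'$. Call it *negligible* if the bound is $e^{-cq}$ with $c=c(h')>0$.

Products and derivatives of moderate sequences are moderate. A moderate sequence whose modes satisfy $|k|\ge cq$ is negligible. In particular, a moderate $2\pi/q$-periodic sequence is constant up to a negligible term.

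The hypothesis of Theorem B implies:

**(M)** *If $\operatorname{dist}(E_q,\Sigma)\to0$, then the transfer matrices of length at most $q$, at frequency $p/q$ and energy $E_q\in\mathbb C$, are uniformly moderate.*

To see this, fix $E\in\Sigma$, $h'<h$ and $\delta>0$. The uniform upper bound in the subadditive ergodic theorem for uniquely ergodic maps [F] gives $n$ with $\|(A_E)_n\|<e^{\delta n}$ on the lines $\operatorname{Im}\theta=\pm h'$. By the maximum principle this holds on the strip. The inequality persists for nearby energies and frequencies. Compactness of $\Sigma$ and submultiplicativity give (M).

The next lemma is due to Avila [A1, §2]. We give a short proof using the logarithm of the monodromy.

**Lemma 8.** *Let $E\in\Sigma$, $A=A_E$ and $h'<h$. There are real analytic $PSL(2,\mathbb R)$-valued maps $B$ on $\mathbb T$, holomorphic on $|\operatorname{Im}\theta|\le h'$, for which $B(\theta+2\pi\alpha)^{-1}A(\theta)B(\theta)$ is arbitrarily close on that strip to a constant rotation.*

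*Proof.* It suffices to find moderate $B$ that work for the shift $\alpha_q$, because then $B(\theta+2\pi\alpha)-B(\theta+\alpha_q)$ is negligible. Let $A_k$ denote the iterates over the shift $\alpha_q$.

The trace of $A_q$ is moderate and $2\pi/q$-periodic. So it is a real constant up to a negligible term. By (S4), for a suitable sign $s$, the logarithm $X=\log(sA_q)$ is moderate and real on $\mathbb T$, with eigenvalues $o(q)$. It satisfies $A(\theta)X(\theta)=X(\theta+\alpha_q)A(\theta)$.

Put $\tilde A=Ae^{-X/q}$. Its iterates $\tilde A_k=A_ke^{-kX/q}$ are moderate for $k\le q$, and $\tilde A_q=sI$. The operator $(Tu)(\theta+\alpha_q)=\tilde A(\theta)u(\theta)$ satisfies $T^q=s$. It preserves the Hermitian form
$$\langle u,w\rangle=\frac i2\int_{\mathbb T}\det(u,\bar w)\,d\theta.$$

Decompose the constant vector $u=(1,i)$, which has $\langle u,u\rangle=1$, as the sum of the vectors
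$$u_\zeta=\frac1q\sum_{k=0}^{q-1}\zeta^{-k}T^ku,\qquad\zeta^q=s.$$
They are moderate, satisfy $Tu_\zeta=\zeta u_\zeta$, and are mutually orthogonal. So $\langle u_\zeta,u_\zeta\rangle\ge1/q$ for some $\zeta$.

Let $B_0$ be the holomorphic extension of the matrix with columns $\operatorname{Re}u_\zeta$ and $\operatorname{Im}u_\zeta$. Then $\tilde AB_0=B_0(\cdot+\alpha_q)R$, where $R$ is a rotation with $R^{2q}=I$. Hence $\det B_0$ is moderate and $2\pi/q$-periodic, and its mean is at least $1/q$. It follows that $B_1=B_0/\sqrt{\det B_0}$ is moderate, and
$$B_1(\cdot+\alpha_q)^{-1}AB_1=Re^{Y/q},\qquad Y=B_1^{-1}XB_1,\qquad RYR^{-1}=Y(\cdot+\alpha_q).$$

In $SU(1,1)$ coordinates, $R=\pm Z_m(\alpha_q)$ for an integer $m$ with $|m|\le q/2$. Write $Y=(a,b)$. Then $a$ has modes in $q\mathbb Z$ and $b$ has modes in $m+q\mathbb Z$. Pass to a subsequence along which $|m|/q$ converges.

If the limit is positive, then $Y-\hat a(0)J$ is negligible, and $B=B_1$ works.

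If the limit is zero, then $B_2=B_1Z_m$ is moderate. It conjugates $A$ to $\pm\exp(B_2^{-1}XB_2/q)$, which is moderate and $2\pi/q$-periodic. Up to a negligible term, this equals its value $\pm e^\Lambda$ at $\theta=0$. Here $\Lambda\in sl(2,\mathbb R)$ has norm at most $e^{o(q)}$ and eigenvalues $o(1)$.

Rotate and rescale $\Lambda$ as in Lemma 3, with the moderate scaling factor $\min(\sqrt{|x/y|},\,q(1+|x|))$. Its norm becomes at most $\max(\sqrt{|xy|},1/q)\to0$. So the conjugated cocycle is $\pm I+o(1)$. ∎

Now put $\omega=(1,\alpha)$ and use the norm $|k|=\max(|k_2|,|k\cdot\omega|)$. Then $\beta(\omega)=\beta(\alpha)$.

**Lemma 9** (cf. [YZ]). *Given $h_0,\varepsilon_*>0$, there is $\varepsilon'>0$ with the following property. If $A:\mathbb T\to SU(1,1)$ and $\|A-e^{2\pi\rho J}\|_{h_0}<\varepsilon'$ with $|\rho|\le\frac12$, then $A(\theta)$ is the time-$2\pi$ transfer matrix, starting at $(0,\theta)$, of a system $\rho J+F$ with $\|F\|_{h_0}\le\varepsilon_*$.*

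*Proof.* Given $f=(a,b)$ on $\mathbb T$, define $F$ on $\mathbb T^2$ by replacing each $e^{ik\theta}$ by $e^{i(l\theta_1+k\theta_2)}$. Choose the integer $l$ so that $|\xi|\le\frac12$, where $\xi=l+k\alpha$ for $a$ and $\xi=l+k\alpha-2\rho$ for $b$. The first component stays real, and $\|F\|_{h_0}\le e^{2h_0}\|f\|_{h_0}$.

Let $\Phi_f$ be the resulting transfer matrix. By the Dyson series, $f\mapsto\log(e^{-2\pi\rho J}\Phi_f)$ is analytic near $0$ in the norm $\|\cdot\|_{h_0}$, with bounds uniform in $\rho$. Its derivative at $0$ multiplies each mode by $\int_0^{2\pi}e^{i\xi x}dx$, which has modulus in $[4,2\pi]$. The inverse function theorem gives the claim. ∎

*Proof of Theorem B.* Choose $2\beta(\alpha)<h_1<h_0<h'<h$, and let $\varepsilon_*$ be given by Proposition 6. Apply Lemma 8 at a point of $\Sigma$, and use the same $B$ for all $E$ in a small interval $V$ about that point. Lemma 9 gives systems $\mathcal A_E=\rho J+F_E$ with $\|F_E\|_{h_0}\le\varepsilon_*$ and
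$$L(E)=2\pi L(\mathcal A_E),\qquad2\operatorname{rot}\mathcal A_E\equiv\pm N(E)+d\alpha\pmod1.$$
Here $\rho$, the sign and the integer $d$ do not depend on $E\in V$.

By (S2), $\mathcal A_E$ has a label when $E\notin\Sigma$. Shrink $V$ so that $N$ varies by less than $\frac12$ on it. The quantity $2\operatorname{rot}\mathcal A_E$ varies by at most $4\varepsilon_*<\frac12$. So the labels $m,m'$ of $E,E'\in V\setminus\Sigma$ satisfy $|(m-m')\cdot\omega|=|N(E)-N(E')|$.

Corollary 7 now gives the second bound in (3) on $V$. Finitely many such intervals cover $\Sigma$. The remark after Lemma 1 gives the homogeneity bound for all sufficiently small $\sigma$, uniformly on $\Sigma$. Since $\Sigma$ is compact, this suffices. ∎

## 6. The obstruction

### 6.1. Local ground state energies

The next two lemmas hold for both (1) and (2).

**Lemma 10.** *Suppose $\Sigma$ is homogeneous and $L=0$ on $\Sigma$. Then there is $\gamma>0$ such that $L(z)\le C|z-E|^\gamma$ for $E\in\Sigma$ and $|z-E|\le1$, locally uniformly in $E$.*

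*Proof.* This is the classical harmonic measure argument. Let $M(r)=\max_{|z-E|\le r}L(z)$, with $r$ small. The function $f=M(4r)-L$ is nonnegative and superharmonic in the disc $D(E,4r)$, and equals $M(4r)$ on $\Sigma$.

By homogeneity, $\Sigma\cap(E-r,E+r)$ has harmonic measure at least $c$ in the upper half of this disc, seen from any point of $D(E+ir,r/2)$. So $f\ge cM(4r)$ on $D(E+ir,r/2)$. The minimum principle then gives $f\ge c'M(4r)$ for $|z-E|\le r$. Thus $M(r)\le(1-c')M(4r)$, and we iterate. ∎

Let $E_0=\min\Sigma$. For an integer $\ell\ge2$, let $e_\ell(\theta)\ge E_0$ be the lowest Dirichlet eigenvalue of $H_\theta$ on $(-\ell,\ell)$.

If $\psi>0$ solves $H_\theta\psi=z\psi$ and $\chi$ is real with $\chi(\pm\ell)=0$, the ground state identity on $[-\ell,\ell]$ reads
$$\langle\chi\psi,(H_\theta-z)\chi\psi\rangle=\int\chi'^2\psi^2\quad\text{or}\quad\sum_n(\chi_{n+1}-\chi_n)^2\psi_n\psi_{n+1}.\tag{9}$$

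**Lemma 11.** *If $L(E_0-\sigma)=O(\sigma^\gamma)$ as $\sigma\downarrow0$ for some $\gamma>0$, then there is $M$ such that*
$$\int\sqrt{e_\ell(\theta)-E_0}\,d\theta\le M\frac{\log\ell}\ell\qquad(\ell\ge2).\tag{10}$$

*Proof.* Let $\sigma=\ell^{-1/\gamma}$ and $z=E_0-\sigma$. Let $\psi>0$ be the solution decaying at $+\infty$, and let $G$ be the Green function at $z$.

With $H^0\ge0$ the free Laplacian, we have $c\sigma(1+H^0)\le H_\theta-z\le C(1+H^0)$ as forms. So $c\le G(x,x)\le C/\sigma$. Since $G$ is positive definite,
$$\frac{\psi(y)}{\psi(x)}=\frac{G(x,y)}{G(x,x)}\le C\sigma^{-1/2}\qquad(y\ge x).$$
In particular, $c\sigma^{1/2}\psi(\ell)\le\psi\le C\sigma^{-1/2}\psi(-\ell)$ on $[-\ell,\ell]$.

Put $w=e_\ell(\theta)-z$, which is positive and bounded. Take $\chi=e^{\mu(\ell-|x|)}-1$, where $\mu=c\sqrt w$ and $c$ is small. By (9), with sums in place of integrals on the lattice,
$$w\int\chi^2\psi^2\le\frac w2\int(\chi^2+1)\psi^2.$$
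So $\int\chi^2\psi^2\le\int\psi^2$. Restricting the left side to $|x|\le\ell/2$ and using the bounds on $\psi$, we get
$$e^{\mu\ell/2}\le C\sigma^{-1}\psi(-\ell)/\psi(\ell).$$
Take logarithms and average over $\theta$. The mean of $\log(\psi(-\ell)/\psi(\ell))$ is $2\ell L(z)=O(1)$, and (10) follows. ∎

### 6.2. Proof of Theorem A, part 2

For small $\varepsilon$, (8), Proposition 6(a) and (S2) show that $L=0$ on $\Sigma$ for every $U\in\mathcal P(\varepsilon,\kappa)$. This uses no arithmetic assumption.

Let $\mathcal F_M$ be the set of $U\in\mathcal P(\varepsilon,\kappa)$ satisfying (10). It is closed, because $e_\ell$ and $E_0$ are Lipschitz in $U$. By Lemmas 10 and 11, every $U$ with homogeneous spectrum lies in $\mathcal F_M$ for some integer $M$. By Baire's theorem, it suffices to show that each $\mathcal F_M$ has empty interior.

Suppose $U$ is an interior point. Choose $\beta_2>\kappa/2$ and arbitrarily large $q\in\mathbb Z^2$ with $|q\cdot\omega|\le e^{-\beta_2|q|}$. Let $U^0$ be $U$ with the modes $\pm q$ deleted, and put
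$$U^1=U^0+2w\cos(q\cdot\theta),\qquad w=\varepsilon e^{-\kappa|q|},\qquad\ell=\lfloor e^{\beta_2|q|}/2\rfloor.$$
For large $q$, both $U^0$ and $U^1$ lie in $\mathcal F_M$.

For $|x|\le\ell$, the phase $q\cdot(\theta+\omega x)$ stays within $\frac12$ of $q\cdot\theta$. Hence $e^1_\ell-e^0_\ell\ge w$ when $q\cdot\theta$ is within $\frac12$ of $0$ modulo $2\pi$. Likewise $e^1_\ell-e^0_\ell\le-w$ when it is within $\frac12$ of $\pi$. Each of these two sets has measure $1/(2\pi)$.

By (10) and Markov's inequality, each set contains a point where
$$0\le e^i_\ell-E_0^i\le r:=C(M\log\ell/\ell)^2\qquad\text{for both }i=0,1.$$
Thus $w-r\le E^1_0-E^0_0\le r-w$. So $w\le r\le C|q|^2e^{-2\beta_2|q|}$. This is false for large $q$, since $2\beta_2>\kappa$. ∎

### 6.3. Proof of Theorem C

By (S3) we may assume $\lambda<1$. Put $h=-\log\lambda$. Then $L(E,y)=0$ for $E\in\Sigma$ and $|y|<h$.

**Part 1.** Homogeneity follows from Theorem B if $\beta(\alpha)>0$, and from [LYZZ] if $\beta(\alpha)=0$. Lemma 10 and (4) then give Hölder continuity of $N$.

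**Part 2.** If $\Sigma$ were homogeneous, Lemma 10 would give the hypothesis of Lemma 11. Hölder continuity of $N$ would give it too, since
$$L(E_0-\sigma)=\int\log\Big(1+\frac\sigma{t-E_0}\Big)dN(t).$$
So it suffices to disprove (10).

Choose $h/2<\beta_3<\beta_2<\beta(\alpha)$, and reduced fractions $p/q$ with $q\to\infty$ such that $\delta=2\pi\alpha-\alpha_q$ satisfies $|\delta|\le e^{-\beta_2q}$. We use the terminology of Section 5.

*Step 1: the periodic ground state.* Let $\mathsf H(\theta)$ be the operator (2) with frequency $p/q$, acting on $\ell^2(\mathbb Z/q\mathbb Z)$. For real $\theta$, its lowest eigenvalue $e(\theta)$ is simple. By covariance, the positive unit eigenvector has the form $\mathbf u=(u(\theta+j\alpha_q))_j$.

By (S3), $e(\theta)$ is within $o(1)$ of $\Sigma$, so (M) applies. Some entry of $\mathbf u$ is at least $q^{-1/2}$. Neighboring entries are comparable, by positivity and the eigenvalue equation. Hence
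$$e^{-o(q)}\le u\le1\quad\text{on }\mathbb T.\tag{11}$$

If $\chi\mathbf u$ is a real unit vector orthogonal to $\mathbf u$, then $\chi$ changes sign and $\max|\chi|\ge1$. So $\sum(\chi_{j+1}-\chi_j)^2\ge1/q$. By the cyclic version of (9) and by (11), the gap between the two lowest eigenvalues is at least $e^{-o(q)}$.

*Step 2: analytic continuation.* Put $\theta_*=\pi/(2q)$, $e_*=e(\theta_*)$ and $f(E)=\det(\mathsf H(\theta_*)-E)$. The function $\det(\mathsf H(\theta)-E)$ is a $2\pi/q$-periodic trigonometric polynomial of degree $q$. This gives Chambers' formula
$$\det(\mathsf H(\theta)-E)=f(E)\pm2\lambda^q\cos q\theta.\tag{12}$$

Let $D_{[k,l]}$ be the Dirichlet determinant of the periodic operator minus $E$ on $[k,l]$, equal to $1$ for an empty interval. Cofactor expansion gives
$$\operatorname{adj}(\mathsf H-E)_{ii}=D_{[i+1,i+q-1]},\qquad\operatorname{adj}(\mathsf H-E)_{ij}=D_{[i+1,j-1]}+D_{[j+1,i+q-1]}\quad(i<j).$$
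These determinants are entries of transfer matrices. By (M), the adjugate is moderate and $|f'(E)|\le e^{o(q)}$ whenever $E-e_*=o(1)$.

At $(\theta_*,e_*)$ the adjugate equals $|f'(e_*)|\mathbf u\mathbf u^T$. Its $(0,1)$ entry is $1+D_{[2,q-1]}$, which is at least $1$ by eigenvalue interlacing. So $|f'(e_*)|\ge1$.

Let $r$ be $1/(4q)$ times the gap between the two lowest eigenvalues at $\theta_*$. Then $e^{-o(q)}\le r=o(1)$. Factoring $f$ gives
$$|f(E)|\ge|E-e_*|/2\qquad(|E-e_*|\le r).$$

The function $\lambda^q\cos q\theta$ is negligible. By (12) and Rouché's theorem, $\mathsf H(\theta)$ has exactly one eigenvalue in this disc, and its distance to $e_*$ is negligible. For real $\theta$ it is $e(\theta)$, by continuity. On the circle $|E-e_*|=r$ the determinant has modulus at least $r/4$, so the resolvent is moderate there. Hence the spectral projection and the reduced resolvent,
$$P=-\frac1{2\pi i}\oint(\mathsf H-E)^{-1}dE,\qquad S=\frac1{2\pi i}\oint\frac{(\mathsf H-E)^{-1}}{E-e(\theta)}\,dE,$$
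are moderate. By (11), each fixed derivative of $u=\sqrt{P_{00}}$ is at most $e^{o(q)}$ on $\mathbb T$.

Put $w=\lambda^q/(2\max_{|E-e_*|\le r}|f'(E)|)$, so that $w=e^{-hq+o(q)}$. By (12),
$$|e(\theta)-e_*|\ge2w\quad\text{for real }\theta\text{ with }|\cos q\theta|\ge\tfrac12.\tag{13}$$
Moreover, $e(\theta)-e_*$ has opposite signs on the two sets $\{\pm\cos q\theta\ge\frac12\}$.

*Step 3: correcting the frequency.* Let $(\mathsf K\mathbf x)_j=x_{j+1}-x_{j-1}$. Define
$$\tilde u=u+\delta\,(S\mathsf K\mathbf u')_0,\qquad\phi=-\langle\mathbf u,\mathsf K\mathbf u'\rangle=-\operatorname{tr}(\mathsf KP'P).$$
Then $e^{-o(q)}\le\tilde u\le2$ on $\mathbb T$. Taylor expansion in $\delta$, covariance, and the identity $(\mathsf H-e)S=1-P$ give
$$W(\theta):=v(\theta)-\frac{\tilde u(\theta+2\pi\alpha)+\tilde u(\theta-2\pi\alpha)}{\tilde u(\theta)}=e(\theta)+\delta\phi(\theta)+O(\delta^2e^{o(q)}).$$

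The function $\phi$ is moderate and $2\pi/q$-periodic. So on $\mathbb T$ it differs from its mean by at most $e^{-hq+o(q)}$. Since $|\delta|\le e^{-\beta_2q}$ and $2\beta_2>h$, there is a constant $c_q$ such that
$$W=c_q+(e-e_*)+o(w)\quad\text{uniformly on }\mathbb T.\tag{14}$$

*Step 4: failure of (10).* Let $\ell=\lfloor e^{\beta_3q}\rfloor$. The operator $H_\theta-W(\theta+2\pi n\alpha)$ annihilates the positive sequence $\tilde u(\theta+2\pi n\alpha)$. By (9), its lowest Dirichlet eigenvalue on $(-\ell,\ell)$ is nonnegative. Taking $\chi_n=\ell-|n|$ shows that this eigenvalue is at most $e^{o(q)}\ell^{-2}=o(w)$.

For $|n|\le\ell$ we have $q(\theta+2\pi n\alpha)=q\theta+o(1)$ modulo $2\pi$. By (13) and (14), $e_\ell\ge c_q+w$ on one of the sets $\{\pm\cos q\theta\ge\frac23\}$, and $e_\ell\le c_q-w$ on the other. The second inequality implies $E_0\le c_q-w$. Both sets have measure greater than $\frac14$, so
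$$\int\sqrt{e_\ell-E_0}\,d\theta\ge\tfrac14\sqrt{2w}=e^{-hq/2+o(q)}.$$
The right side of (10) is $O(qe^{-\beta_3q})$, and $\beta_3>h/2$. So (10) fails. ∎
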